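# Zeros and global splitting of holomorphic Poisson structures on compact Kähler manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every holomorphic Poisson structure on a compact Kähler manifold with $h^{2,0}=0$ has a zero, and that the closure of every symplectic leaf contains one. This applies to all Fano manifolds, including the twistor spaces of positive quaternionic Kähler manifolds. For an arbitrary compact Kähler Poisson manifold, we compute the minimal rank cohomologically and show that the universal cover splits off a symplectic factor of that dimension. These results prove two conjectures of Druel, Pereira, Pym and Touzet. We also show that every regular foliation with $c_1=0$ on a compact Kähler manifold is a factor of the universal cover. The main new tool is an amenability theorem for complete Kähler manifolds with nef Ricci class.

## 1. Introduction

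Moriyama and Nitta [MN2] identify quaternionic $k$-vector fields on a quaternionic Kähler manifold with holomorphic $k$-vector fields on its twistor space. In [MN1] they use holomorphic Poisson structures on twistor spaces to construct Poisson structures on $S^4$ and $\mathbb HP^n$. The correspondence is linear. It leaves open what the nonlinear condition of integrability forces globally.

The twistor space of a compact positive quaternionic Kähler manifold is Fano. For Fano manifolds, even the first such question has been open: must a holomorphic Poisson structure vanish somewhere? We answer it, together with its analogue for all compact Kähler manifolds.

Throughout, $(X,\omega)$ is a connected compact Kähler manifold of dimension $n$, with universal cover $\widetilde X$.

### Previous work

Bondal [Bo] conjectured in 1993 that, for a Poisson structure on a Fano manifold, the locus of rank at most $2j<n$ has a component of dimension at least $2j+1$. This is known for $n\le5$, by work of Polishchuk [P], Gualtieri–Pym [GP] and Druel–Pereira–Pym–Touzet [D3]. In general these loci were not known to be nonempty.

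Druel, Pereira, Pym and Touzet made three conjectures in [D2]. In the first two, $\pi$ is a holomorphic Poisson structure on $X$ of minimal rank $2k$.

* **Vanishing conjecture** [D2, Conjecture 1.6]. One has $h^{2j,0}(X)\ne0$ for $j\le k$. In particular, $\pi$ has a zero if $h^{2,0}(X)=0$. They proved this for projective $X$ with $n\le6$, for Fano sevenfolds, and for Fano eightfolds with $b_2=1$.

* **Global Weinstein splitting conjecture** [D2, Conjecture 1.4]. There is a Poisson covering $Y\times Z\to X$ with $Y$ symplectic of dimension $2k$. This was known when there is a compact leaf with finite fundamental group [D1], in corank at most one, and for projective $X$ with $k=1$ or $n\le5$; see [D2].

* **Regular foliations are cohomologically Kähler** [D2, Conjecture 3.8]. For a foliation $\mathcal F$ of dimension $p$, this means that the $p$-th power of every Kähler class has nonzero image in $H^p(X,K_{\mathcal F})$. For $c_1(\mathcal F)=0$ it was known in dimension or codimension one, for pseudoeffective $K_X$, for numerically flat $\mathcal F$, and on projective manifolds in dimension or codimension two [T, LPT, D2].

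### Results

Let $L$ be a holomorphic line bundle and let $v\in H^0(X,\Lambda^pT_X\otimes L)$. The contraction $\iota_v\omega^p$ is $\bar\partial$-closed, so it defines a class in $H^p(X,L)$.

**Theorem A.** *Let $\pi$ be a holomorphic Poisson structure on $X$, of minimal rank $2k$.*

1. *The closure of every symplectic leaf contains a point of rank $2k$.*
2. *The integer $k$ is the largest $j$ such that $[\iota_\pi\omega^2]^j\ne0$ in $H^{2j}(X,\mathcal O_X)$. In particular, $h^{2j,0}(X)\neq0$ for $j\le k$.*
3. *There is a holomorphic Poisson isomorphism $\widetilde X\cong Y\times Z$, where $Y$ is symplectic of dimension $2k$ and the Poisson structure of $Z$ has a zero.*

This proves the first two conjectures in full. It also gives a Poisson analogue of Borel's fixed point theorem.

**Corollary B.** *If $h^{2,0}(X)=0$, for example if $X$ is Fano, then the closure of every symplectic leaf of $\pi$ contains a zero of $\pi$.*

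Thus all the loci in Bondal's conjecture are nonempty. We do not prove his bounds on their dimensions.

**Theorem C.** *Let $\mathcal F$ be a possibly singular holomorphic foliation of positive dimension on $X$, with $-K_{\mathcal F}$ nef. Suppose that the closure of some leaf avoids the singular set. Then $\mathcal F$ is cohomologically Kähler.*

*If moreover $c_1(\mathcal F)=0$, then $\mathcal F$ is regular, $K_{\mathcal F}$ is torsion, and $T_X=\mathcal F\oplus\mathcal G$ for a foliation $\mathcal G$. This splitting comes from a product decomposition of $\widetilde X$.*

This proves the third conjecture whenever $-K_{\mathcal F}$ is nef. It also shows that if a foliation with $c_1=0$ has a singular point, then every leaf accumulates on the singular set.

Theorems A and C, and Theorem 2.1 on which they rest, are the new results. To pass from the tangent bundle to the universal cover we use the following statement.

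**Theorem D.** *If $T_X=\mathcal F\oplus\mathcal G$ with both summands integrable, then $\widetilde X\cong Y\times Z$, with $\mathcal F$ and $\mathcal G$ tangent to the respective factors.*

This is the two-summand case of a conjecture of Beauville [Be]. I recall that it was announced in a 2026 OpenAI manuscript, which I have not been able to consult. I therefore do not claim it as new, and I give a complete proof in Section 4.

## 2. Amenability

A connected Kähler manifold $(N,\omega)$ of dimension $m\ge1$ has *bounded geometry* if every point is the centre of a holomorphic coordinate ball of fixed radius in which:

* the metric is uniformly equivalent to the Euclidean metric;
* its derivatives of each order are uniformly bounded.

Such a metric is complete. Let $C_b^\infty(N)$ be the space of real functions whose derivatives of each order, including order zero, are uniformly bounded in these charts.

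We use the following theorem of Cheng and Yau [CY, Theorem 4.4]. If $N$ has bounded geometry, $\varepsilon>0$ and $f\in C_b^\infty(N)$, then there is $\varphi\in C_b^\infty(N)$ such that $\omega'=\omega+i\partial\bar\partial\varphi$ is a Kähler form uniformly equivalent to $\omega$ and
$$(\omega')^m=e^{\varepsilon\varphi+f}\omega^m. \tag{1}$$

**Theorem 2.1.** *Let $(N,\omega)$ have bounded geometry. Suppose that for every $\varepsilon>0$ there is $f\in C_b^\infty(N)$ with*
$$\operatorname{Ric}(\omega)-i\partial\bar\partial f\ge-\varepsilon\omega .$$
*Then for every $\varepsilon>0$ there is a positive, integrable Lipschitz function $w$ such that*
$$\int_N w\,|d\log w|^2\,\omega^m\le 2m^2\varepsilon\int_N w\,\omega^m . \tag{2}$$
*Consequently, $\omega^m$ is not the differential of a bounded smooth form.*

Combining (1) with volume comparison is an idea of Demailly, Peternell and Schneider [DPS], who used it to bound the growth of fundamental groups. Their comparison of $\omega'$ with $\omega$ needs a compact quotient. We replace it by a weighted identity that requires no estimate on $\varphi$ uniform in $\varepsilon$.

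*Proof.* Fix $\varepsilon$ and solve (1). Then
$$\operatorname{Ric}(\omega')=\operatorname{Ric}(\omega)-i\partial\bar\partial f-\varepsilon\, i\partial\bar\partial\varphi\ge-\varepsilon\omega'.$$
By Bishop's theorem, $\omega'$-balls of radius $R$ have volume $O\big(e^{\sqrt{(2m-1)\varepsilon}\,R}\big)$. Fix $o\in N$ and put
$$\rho=\sqrt{2m\varepsilon}\;\operatorname{dist}_{\omega'}(o,\cdot),\qquad u=\tfrac12m\varepsilon\varphi,\qquad w=e^{u-\rho}.$$
The two metrics are equivalent, and $u$ and $du$ are bounded. Hence $w$ is Lipschitz, and both $w$ and $|dw|$ are integrable.

From now on, norms, integrals and $\Delta=\operatorname{div}\operatorname{grad}$ refer to $\omega$ unless marked otherwise. For a real function $h$,
$$\operatorname{tr}_\omega(i\partial h\wedge\bar\partial h)=\tfrac12|dh|^2,\qquad \operatorname{tr}_\omega(i\partial\bar\partial h)=\tfrac12\Delta h.$$
Almost everywhere $|d\rho|_{\omega'}^2\le2m\varepsilon$, so $i\partial\rho\wedge\bar\partial\rho\le m\varepsilon\,\omega'$. Taking the trace with respect to $\omega$ gives
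$$|d\rho|^2\le2m^2\varepsilon+2\Delta u. \tag{3}$$

The vector field $w\operatorname{grad}u$ and its divergence are integrable, and $N$ is complete. We may therefore integrate by parts:
$$\int w\,\Delta u=-\int w\,\langle du,du-d\rho\rangle .$$
Together with (3), this gives
$$\int w\big(|du|^2+|du-d\rho|^2\big)=\int w\big(|d\rho|^2-2\Delta u\big)\le2m^2\varepsilon\int w .$$
Since $d\log w=du-d\rho$, this proves (2).

Finally, suppose that $\omega^m=d\gamma$ with $\gamma$ bounded. Integration by parts and Cauchy–Schwarz give
$$\int w\,\omega^m=-\int dw\wedge\gamma\le C\int|dw|\,\omega^m\le Cm\sqrt{2\varepsilon}\int w\,\omega^m,$$
where $C$ depends only on $m$ and $\sup|\gamma|$. This is impossible for small $\varepsilon$. ∎

## 3. Leaves and cohomology

Let $N\subset X$ be a connected, injectively immersed complex submanifold of dimension $m\geq1$. Call $N$ *tame* if every point of $\overline N$ has a holomorphic chart $B\times B'$ in which $N$ is a union of plaques $B\times\{b\}$, each open in $N$.

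A tame submanifold has bounded geometry for the induced metric. To see this, cover the compact set $\overline N$ by finitely many relatively compact subcharts of such charts, and use balls of a fixed small radius in the plaques. In the same coordinates, every smooth real function defined near $\overline N$ restricts to an element of $C_b^\infty(N)$.

**Proposition 3.1.** *Let $N$ be tame of dimension $m$, and let $L$ be a line bundle on $X$ with $L^{-1}$ nef. Suppose that $v\in H^0(X,\Lambda^mT_X\otimes L)$ is tangent to $N$ and has no zero on $\overline N$. Then $[\iota_v\omega^m]\ne0$ in $H^m(X,L)$.*

*Proof.* Given $\varepsilon>0$, choose a smooth metric on $L^{-1}$ with curvature form $\Theta\ge-\varepsilon\omega$. The section $v$ identifies $L^{-1}|_N$ with $\Lambda^mT_N$. Hence on $N$,
$$\operatorname{Ric}(\omega|_N)=\Theta-i\partial\bar\partial\log|v|^2 .$$
The function $f=-\log|v|^2$ is smooth near $\overline N$. So $N$ satisfies the hypothesis of Theorem 2.1.

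Suppose that $\iota_v\omega^m=\bar\partial\gamma$ for a smooth $L$-valued $(0,m-1)$-form $\gamma$ on $X$. Pull $\gamma$ back to $N$, and use $v$ to identify $L|_N$ with $K_N$. This gives an $(m,m-1)$-form $\gamma'$ on $N$ with
$$d\gamma'=\bar\partial\gamma'=\pm\,\omega^m|_N .$$
The form $\gamma'$ is bounded, because $\gamma$ is bounded and $|v|$ is bounded below on $\overline N$. This contradicts Theorem 2.1. ∎

### Proof of Theorem A, parts 1 and 2

Extend contraction with $\omega$ multiplicatively to a map $\omega^\flat:\Lambda^pT_X\to\Lambda^{0,p}$. A computation in a unitary frame shows that $\omega^\flat(v)$ is a nonzero constant multiple of $\iota_v\omega^p$. It also shows that, for every $(p,0)$-form $\alpha$,
$$\alpha\wedge\omega^\flat(v)\wedge\omega^{n-p}=c_{n,p}\,\langle\alpha,v\rangle\,\omega^n,\qquad c_{n,p}\ne0. \tag{4}$$
Put $\theta=\omega^\flat(\pi)$, so that $\theta^j=\omega^\flat(\pi^j)$. Let $\kappa\geq0$ be the largest integer with $[\theta]^\kappa\ne0$.

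*The rank is at least $2\kappa$ everywhere.* This step is the Hodge-theoretic argument of [LPT, D2]. Choose a holomorphic two-form $\sigma$ such that $\bar\sigma$ represents $[\theta]$. Then $\sigma^\kappa\ne0$. Stokes' theorem and (4) give
$$0\ne\int_X\sigma^\kappa\wedge\bar\sigma^\kappa\wedge\omega^{n-2\kappa}
=\int_X\sigma^\kappa\wedge\theta^\kappa\wedge\omega^{n-2\kappa}
=c_{n,2\kappa}\int_X\langle\sigma^\kappa,\pi^\kappa\rangle\,\omega^n .$$
The pairing is a holomorphic function on $X$. Therefore
$$\langle\sigma^\kappa,\pi^\kappa\rangle\ \text{ is a nonzero constant}, \tag{5}$$
and $k\ge\kappa$.

*Every leaf closure contains a point of rank at most $2\kappa$.* Let $\Lambda$ be the closure of a symplectic leaf. It is invariant under local Hamiltonian flows, so it is a union of leaves. Let $2j$ be the minimal rank on $\Lambda$. We claim that $j\le\kappa$, and may assume $j>0$.

Choose a leaf $N\subset\Lambda$ of dimension $2j$. On $\overline N$, the rank is at most $2j$ by semicontinuity and at least $2j$ by minimality.

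At each point of $\overline N$, Weinstein's local splitting theorem [W] gives a Poisson chart $B\times B'$ with $B$ symplectic of dimension $2j$. If $(b,b')\in N$, then the Poisson structure of $B'$ vanishes at $b'$, so $B\times\{b'\}$ is an open subset of $N$. Thus $N$ is tame.

Proposition 3.1, applied to $v=\pi^j$ and $L=\mathcal O_X$, gives $[\theta]^j\ne0$. This proves the claim.

We now have $k\le j\le\kappa\le k$, which proves parts 1 and 2. ∎

Corollary B follows at once.

### Proof of Theorem A, part 3

We use Theorem D, which is proved independently in Section 4. The construction of the splitting from $\sigma$ follows [D1, §2], which builds on work of Frejlich and Mărcuţ.

Put $A=\pi^\sharp\sigma^\flat\in\operatorname{End}(T_X)$. Its characteristic polynomial is constant on $X$. At a point of rank $2k$, the image of $A$ lies in $P=\operatorname{im}\pi^\sharp$. By (5), $\sigma|_P$ is nondegenerate, so $A|_P$ is invertible. Hence $A$ has exactly $2k$ nonzero eigenvalues, with multiplicity, at every point. We obtain holomorphic subbundles
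$$\mathcal F=\operatorname{im}A^n,\qquad\mathcal G=\ker A^n,\qquad T_X=\mathcal F\oplus\mathcal G,\qquad\operatorname{rk}\mathcal F=2k .$$

The transpose of $A$ satisfies $A\pi^\sharp=\pi^\sharp A^t$. So $\pi^\sharp$ maps $\mathcal F^*$ into $\mathcal F$ and $\mathcal G^*$ into $\mathcal G$. Write $\pi=\pi_{\mathcal F}+\pi_{\mathcal G}$ accordingly.

Since $\mathcal F\subset\operatorname{im}\pi^\sharp$, the bivector $\pi_{\mathcal F}$ is nondegenerate on $\mathcal F$. Its inverse is a holomorphic two-form $\eta$ on $X$ with kernel $\mathcal G$. It is closed because $X$ is compact Kähler. Therefore $\mathcal G$ is integrable, and $\eta$ descends to a symplectic form on its local leaf spaces.

Pull back Darboux coordinates from such a leaf space to functions $y_1,\dots,y_{2k}$. Their differentials annihilate $\mathcal G$, so their $\pi$-brackets are the standard constants. Their Hamiltonian vector fields therefore commute, and they span $\mathcal F$. Hence $\mathcal F$ is integrable.

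Complete $y$ to coordinates $(y,z)$ using first integrals $z$ of $\mathcal F$. The fields $\partial/\partial y_i$ are Hamiltonian, so they preserve $\pi$. It follows that
$$\pi=\pi_{\mathcal F}(y)+\pi_{\mathcal G}(z).$$
The decomposition $\widetilde X\cong Y\times Z$ of Theorem D is thus a Poisson product, with $Y$ symplectic. Finally, $\pi_{\mathcal G}$ vanishes wherever $\pi$ has rank $2k$. ∎

### Proof of Theorem C

Let $p=\dim\mathcal F$, and let $v\in H^0(X,\Lambda^pT_X\otimes K_{\mathcal F})$ define $\mathcal F$. The given leaf is tame by the Frobenius theorem, and $v$ has no zero on its closure. Proposition 3.1 applies to every Kähler form, so $\mathcal F$ is cohomologically Kähler.

By [D2, §3.4], a possibly singular, cohomologically Kähler foliation with $c_1=0$ on a compact Kähler manifold is regular, has torsion canonical bundle, and admits a complementary foliation. Theorem D then gives the product decomposition. ∎

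## 4. Splitting the universal cover

We now prove Theorem D. Every point of $X$ lies in a *product chart* $P'\times P''$, whose factors are tangent to $\mathcal F$ and $\mathcal G$.

Let $S,S'$ be complex manifolds. Call a holomorphic map $\Phi$ from an open subset of $S\times S'$ to $X$ *split* if
$$d\Phi(T_S)\subset\mathcal F,\qquad d\Phi(T_{S'})\subset\mathcal G.$$
In a product chart, a split map has the local form $(u(z),v(w))$. A split germ is therefore determined by its restrictions to the two axes. Analytic continuation preserves the property of being split.

We use two known facts.

**(H)** A meromorphic map from a Hartogs figure in $\mathbb C^2$ to a compact Kähler manifold extends meromorphically to the associated bidisc [I].

**(E)** There is $\varepsilon_0>0$ such that every holomorphic map $D(c,2r)\to X$ of area less than $\varepsilon_0$ sends $D(c,r)$ into a product chart. This follows from the mean value inequality [MS, Lemma 4.3.1] and the compactness of $X$.

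**Lemma 4.1.** *A meromorphic map $\Phi$ from a domain in $\mathbb C^2$ to $X$ that is split on a nonempty open set is holomorphic.*

*Proof.* Resolve a point of indeterminacy $(z_0,w_0)$ by blow-ups, obtaining a holomorphic map $\widehat\Phi$. Near a general point of an exceptional curve, choose coordinates $(t,s)$ in which the curve is $t=0$ and $z-z_0=t^e$, with $e\geq1$.

For a coordinate $y$ on the first factor of a product chart, $d(y\circ\widehat\Phi)\wedge dz=0$. Hence $y\circ\widehat\Phi$ does not depend on $s$. The same argument with $w$ applies to the second factor. So $\widehat\Phi$ is constant on the connected exceptional fibre, and $\Phi$ extends holomorphically. ∎

On $\mathbb C^2$ we now use the coordinates $(\tau,\ell)$ given by
$$z=\tau+\ell,\qquad w=\tau-\ell.$$
Let $K$ be the supremum of the norm of $\mathrm{id}_{\mathcal F}\oplus(-\mathrm{id}_{\mathcal G})$. Every split map satisfies
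$$|\partial_\ell\Phi|\le K|\partial_\tau\Phi| . \tag{6}$$
For real $t$, put
$$E(r,t)=\int_{D(0,r)\times\{t\}}\Phi^*\omega .$$

**Lemma 4.2.** *Let $\Phi$ be split near the truncated cone $\{t_0\le t\le t_1,\ |\tau|\le r-K(t-t_0)\}$. Then $E(r-K(t-t_0),t)$ is nonincreasing in $t$.*

*Proof.* Let $s$ be arc length on the boundary circle in the $\tau$-plane. Since $d\omega=0$, the derivative in $t$ equals
$$\oint\Big(\omega(\partial_t\Phi,\partial_s\Phi)-K|\partial_s\Phi|^2\Big)\,ds .$$
This is nonpositive by (6). ∎

The next lemma continues a split map over a distance that does not depend on its area.

**Lemma 4.3.** *Put $C=K+4$. A split map defined near $\overline D(0,R)\times\{0\}$ continues analytically along the segment $\{0\}\times[0,R/(8C)]$.*

*Proof.* Choose $\delta>0$ with
$$8\delta\,E(R,0)/\varepsilon_0\le R/4,\qquad (C+8)\delta<R/2.$$
We construct successive pairs $(r,t)$ such that $\Phi$ is defined near $\overline D(0,r)\times[0,t]$. Start with $(R,0)$. While $r\ge R/2$, consider the area of $\Phi$ on the annulus $r-8\delta<|\tau|<r$ at $\ell=t$.

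*(a) The area is at least $\varepsilon_0$.* Replace $r$ by $r-8\delta$. Then $E(r,t)$ drops by at least $\varepsilon_0$.

*(b) The area is less than $\varepsilon_0$.* Let $|c|=r-4\delta$. By (E), the disc $D(c,2\delta)\times\{t\}$ maps into a product chart. Write $\Phi(\tau,t)=(u(\tau),v(\tau))$ there. The formula
$$\Phi(\tau,\ell)=\big(u(\tau+\ell-t),\,v(\tau-\ell+t)\big)$$
continues $\Phi$ to $D(c,\delta)\times D(t,\delta)$.

By the identity theorem, these continuations glue over
$$\{r-5\delta<|\tau|<r-3\delta\}\times D(t,\delta).$$
Together with $D(0,r-3\delta)\times D(t,\delta')$, for small $\delta'$, this set forms a Hartogs figure. By (H) and Lemma 4.1, $\Phi$ continues to $D(0,r-3\delta)\times D(t,\delta)$.

Replace $(r,t)$ by $(r-C\delta,\ t+\delta/2)$. Lemma 4.2, applied with initial radius $r-4\delta$, shows that $E(r,t)$ does not increase.

Case (a) occurs at most $E(R,0)/\varepsilon_0$ times, so it decreases $r$ by at most $R/4$ in total. When the process stops, case (b) has therefore decreased $r$ by at least $R/4$. Hence $t\ge R/(8C)$. ∎

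**Lemma 4.4.** *Let $B,B'$ be complex balls. Let $f:B\to X$ and $g:B'\to X$ be holomorphic maps tangent to $\mathcal F$ and $\mathcal G$ respectively, with $f(a)=g(b)$. Then there is a split map $\Phi:B\times B'\to X$ with $\Phi(\cdot,b)=f$ and $\Phi(a,\cdot)=g$.*

*Proof.* We may take unit balls and $a=b=0$. A product chart defines $\Phi$ near the origin. Exhaust $B\times B'$ by the relatively compact convex domains $U_s=\{\mu<s\}$, where
$$\mu(x,y)=\frac{|x|^2}{1-|x|^2}+\frac{|y|^2}{1-|y|^2}.$$
It suffices to show that if $\Phi$ is defined on $U_s$, then it extends to a neighbourhood of $\overline{U_s}$.

For this it is enough to continue $\Phi$ to each $p=(x_0,y_0)\in\partial U_s$ along some segment starting in $U_s$. Indeed, by convexity the resulting maps on small balls centred at boundary points agree with $\Phi$ and with each other.

Suppose first that $y_0=0$. Cover $f([0,x_0])$ by a finite chain of product charts. In each chart the germ has the form $(u(x),v(y))$, where $u$ is the first component of $f$. So it continues along $[0,x_0]\times\{0\}$. The case $x_0=0$ is symmetric.

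Now suppose that $x_0,y_0\ne0$. Consider the plane
$$\Pi=\{(\alpha x_0,\beta y_0):\alpha,\beta\in\mathbb C\}.$$
The derivatives $\mu_\alpha$ and $\mu_\beta$ at $p$ are nonzero. Use the coordinates
$$z=\mu_\alpha(p)(\alpha-1),\qquad w=-\mu_\beta(p)(\beta-1),$$
and the corresponding $(\tau,\ell)$. Then $\Phi|_\Pi$ is split, and
$$\mu-s=4\operatorname{Re}\ell+O(|\tau|^2+|\ell|^2).$$
For small $t>0$, the disc $\{|\tau|\le8Ct,\ \ell=-t\}$ lies in $U_s$. Lemma 4.3 continues $\Phi|_\Pi$ from its centre to $p$. In particular, $\Phi|_{\Pi\cap U_s}$ has a limit at $p$.

Take a product chart around this limit. For $\lambda<1$ close to $1$, put
$$Q=[\lambda x_0,x_0]\times[\lambda y_0,y_0].$$
Then $Q\setminus\{p\}$ lies in $U_s$ and maps into the chart. Write $\Phi=(\Phi',\Phi'')$ there. The map
$$(x,y)\longmapsto\big(\Phi'(x,\lambda y_0),\ \Phi''(\lambda x_0,y)\big)$$
is holomorphic near $Q$ in $B\times B'$, and it agrees with $\Phi$ near $\lambda p$. It is the required continuation. ∎

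### Proof of Theorem D

In a product chart, define
$$(x',x'')*(y',y'')=(x',y'').$$
This gives a canonical split germ $X\times X\to X$ at every point of the diagonal. Fix $o\in X$. We claim that the germ at $(o,o)$ continues along every path $(\gamma_1,\gamma_2)$ starting there.

Let $\gamma:[-1,1]\to X$ be $\gamma_1$ reversed, followed by $\gamma_2$. Choose a partition $(t_i)$ and coordinate balls $B_i$, each contained in a product chart, with $\gamma([t_{i-1},t_i])\subset B_i$. Put $p_i=\gamma(t_i)$.

We construct split maps $\Phi_{ij}:B_i\times B_j\to X$, for $i\le j$, by induction on $j-i$. Set $\Phi_{ii}=*$. For $i<j$ we require
$$\Phi_{ij}=\Phi_{i,j-1}\ \text{ near }B_i\times\{p_{j-1}\},\qquad
\Phi_{ij}=\Phi_{i+1,j}\ \text{ near }\{p_i\}\times B_j. \tag{7}$$
The two maps on the right have the same germ at $(p_i,p_{j-1})$. It is the canonical germ if $j=i+1$, and the germ of $\Phi_{i+1,j-1}$ otherwise.

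Apply Lemma 4.4 to $\Phi_{i,j-1}(\cdot,p_{j-1})$ and $\Phi_{i+1,j}(p_i,\cdot)$. The resulting map has this same germ, so it satisfies (7) by the identity theorem.

The maps $\Phi_{ij}$ give a continuous family of germs at the points $(\gamma(s),\gamma(t))$ with $s\le t$. Restricting to $s=-t$ proves the claim.

By the monodromy theorem, $*$ extends to $\widetilde X\times\widetilde X$. Choose a lift of $o$, and lift the extension to a split map
$$*:\widetilde X\times\widetilde X\to\widetilde X,\qquad o*o=o.$$
The identities
$$x*x=x,\qquad (x*y)*z=x*z=x*(y*z)$$
hold near $o$, hence everywhere. Thus $x\mapsto x*o$ and $x\mapsto o*x$ are holomorphic retractions. Their images $Y$ and $Z$ are therefore submanifolds.

By the same identities, $*:Y\times Z\to\widetilde X$ has inverse $x\mapsto(x*o,\,o*x)$. Since $*$ is split, the factors are tangent to $\mathcal F$ and $\mathcal G$. ∎

## 5. Quaternionic polyvector fields

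Let $M$ be a compact quaternionic Kähler manifold of positive scalar curvature, with $T_{\mathbb C}M=E\otimes H$. Let $V\in\Gamma(\Lambda^pE\otimes S^pH)$ be a quaternionic $p$-vector field, $p\geq1$. In the notation of [MN2], put
$$\zeta=\operatorname{tr}\mathfrak D_{\wedge^pE}V\in\Gamma(\Lambda^{p-1}E\otimes S^{p+1}H).$$
Let $V'$ be the holomorphic $p$-vector field on the twistor space corresponding to $V$.

**Corollary 5.1.** *Suppose that $p=2$ and $V'$ is Poisson, or that $V'$ is decomposable and integrable away from its zeros. Then there are $x\in M$ and $0\ne h\in H_x^*$ with*
$$V_x(h^p)=0,\qquad\zeta_x(h^{p+1})=0.$$
*In the Poisson case, such a point $[h]$ lies in the closure of every symplectic leaf.*

*Proof.* By [MN2, §6], the two expressions correspond to the horizontal component and the remaining component of $V'$ at $[h]$. So we must show that $V'$ has a zero.

The twistor space is Fano, so its groups $H^p(\mathcal O)$ vanish for $p>0$. The Poisson case is then Corollary B. In the other case, a nowhere vanishing $V'$ would define a regular foliation, and any of its leaves would contradict Proposition 3.1. ∎

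Integrability is essential. On $\mathbb CP^{2q+1}$ with $q\ge2$, the bundle $\Lambda^2T$ is globally generated of rank greater than $2q+1$. Hence the lift of a general quaternionic $2$-vector field on $\mathbb HP^q$ has no zero.
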